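\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bx}{\boldsymbol x}
\newcommand{\bff}{\boldsymbol f}
\newcommand{\bp}{\boldsymbol p}
\newcommand{\ba}{\boldsymbol a}
\newcommand{\bb}{\boldsymbol b}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\Ent}{\mathbf H}

\begin{document}

\title{Sharp decay for trilinear oscillatory integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a factor $|\lambda|^{\varepsilon}$, the norm of the form $\int e^{i\lambda\phi}\chi\prod_{j=1}^3f_j(x_j)\,d\bx$ on every product $L^{p_1}\times L^{p_2}\times L^{p_3}$ with $p_j\ge2$, for smooth phases obeying an explicit generic condition of third order. For bounded functions the decay exponent is $5/6$. This answers the trilinear, one-dimensional case of a question of Christ at generic points of every real analytic phase. It also shows that the optimal smoothing exponent of a curved three-web is $1/3$.
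\end{abstract}

\maketitle

\section{Introduction}

Let $\phi$ be a smooth real function on an open subset of $\R^3$, and let $\chi$ be smooth with compact support in that set. We study the form
\begin{equation}\label{form}
\Lambda(\bff)=\int_{\R^3}e^{i\lambda\phi(\bx)}\chi(\bx)f_1(x_1)f_2(x_2)f_3(x_3)\,d\bx
\end{equation}
and ask how fast its norm on $\prod_jL^{p_j}(\R)$ decays as $|\lambda|\to\infty$.

For two functions, H\"ormander \cite{Ho} showed that a nonvanishing mixed derivative gives the rate $|\lambda|^{-1/2}$, and Phong and Stein \cite{PS} treated all analytic phases on $L^2$. The multilinear theory began with Phong, Stein and Sturm \cite{PSS} and Carbery and Wright \cite{CW}. In the range $p_j\ge2$, Gilula, Gressman and Xiao \cite{GGX} showed under a nondegeneracy hypothesis that the Newton polyhedron decides which exponents below $1/2$ are admissible. Their argument uses oscillation in two variables at a time, and so it stops at $1/2$.

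Christ \cite[Question 1.1]{Ch} asked for the optimal exponent near a given point when the $f_j$ are bounded. He showed by examples that beyond $1/2$ it is not governed by the Newton polyhedron, and he crossed that threshold for generic trilinear phases. Subscripts on $\phi$ will denote partial derivatives.

\begin{theoremA}[\cite{Ch}]
Let $\phi$ be real analytic near $[0,1]^3$, with $\phi_{12}\phi_{23}\phi_{31}\ne0$. Suppose that there are no analytic functions $g_j$ for which the gradient of $\phi-\sum_jg_j(x_j)$ vanishes on a piece of a hypersurface. Then the form \eqref{form}, with $\chi$ replaced by the indicator of $[0,1]^3$, is $O(|\lambda|^{-\gamma}\prod_j\|f_j\|_2)$ for some $\gamma>1/2$.
\end{theoremA}

On $L^2$ the problem can be approached through operators with fold singularities. Wang and Zhang \cite{WZ} derive a trilinear oscillatory estimate in this way, and Pham \cite{Ph} uses folds for related questions of Elekes--R\'onyai type. For the related convolution forms in the framework of \cite{CLTT}, explicit rates are due to Li \cite{Li} and to Gressman and Xiao \cite{GX}; see also Gressman and Urheim \cite{GU}. As far as we know, the optimal exponent in \eqref{form} for a generic phase and bounded functions has remained unknown.

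We find it under the following hypothesis:
\begin{equation}\label{nondeg}
\phi_{12}\phi_{23}\phi_{31}\ne0\quad\text{and}\quad\omega\wedge d\omega\ne0,\qquad\text{where }\ \omega=\frac{dx_1}{\phi_{23}}+\frac{dx_2}{\phi_{31}}+\frac{dx_3}{\phi_{12}}.
\end{equation}
This is an open and dense condition on the $3$-jet of $\phi$. It holds, for instance, for $x_1x_2+x_2x_3+x_3x_1+x_1x_2^2$ near the origin.

\begin{theorem}\label{main}
Suppose that \eqref{nondeg} holds on the support of $\chi$. Let $p_1,p_2,p_3\in[2,\infty]$ and put
\[
\gamma(\bp)=\min\Big\{\frac56,\ \ \frac76-\frac13\sum_{j=1}^3\frac1{p_j},\ \ 1-\frac1{2\min_jp_j}\Big\}.
\]
Then for every $\varepsilon>0$ and $|\lambda|\ge1$,
\begin{equation}\label{maineq}
|\Lambda(\bff)|\le C_\varepsilon|\lambda|^{-\gamma(\bp)+\varepsilon}\prod_{j=1}^3\|f_j\|_{p_j}.
\end{equation}
If $\chi\not\equiv0$, the norm of $\Lambda$ is at least $c|\lambda|^{-\gamma(\bp)}$ for all large $|\lambda|$.
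\end{theorem}

The main case is the exponent $5/6$, which is reached already on $L^3\times L^3\times L^3$. We claim no novelty for the value $2/3$ on $L^2\times L^2\times L^2$, although the proof covers it. We do not know whether the factor $|\lambda|^\varepsilon$ can be removed in the main case.

Let $\gamma_\phi(\bx)$ be the supremum of the decay exponents that are valid for bounded functions and all cutoffs supported sufficiently near $\bx$. Theorem \ref{main} supplies the only nonelementary case of the following classification.

\begin{corollary}\label{class}
Let $\phi$ be real analytic on a connected open subset of $\R^3$. Outside a proper analytic subset, $\gamma_\phi$ is constant. It equals $0$, $1/2$ or $1$ if exactly three, two or one of $\phi_{12},\phi_{23},\phi_{31}$, respectively, vanish identically. If none does, it equals $1/2$ when $\omega\wedge d\omega\equiv0$, and $5/6$ otherwise.
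\end{corollary}

Christ used Theorem A to show that curved three-webs smooth by some positive amount. Three functions $\varphi^1,\varphi^2,\varphi^3$ in the plane, with pairwise independent gradients, form a \emph{curved web} if $\partial_1\partial_2\log|\partial_1\varphi^3/\partial_2\varphi^3|\ne0$ in the local coordinates $(\varphi^1,\varphi^2)$. An example is $(x,\,x+t,\,x+t^2)$ for $t\notin\{0,\frac14,\frac12\}$.

\begin{corollary}\label{web}
If smooth functions $\varphi^j$ form a curved web on the support of $\chi\in C_c^\infty(\R^2)$, then for every $s<1/3$,
\[
\Big|\int_{\R^2}\chi\prod_{j=1}^3f_j\circ\varphi^j\Big|\lesssim\|f_1\|_3\|f_2\|_3\|f_3\|_{W^{-s,3}}.
\]
If $\chi\not\equiv0$, this fails for $s>1/3$, even with $3$ replaced by any larger finite exponent.
\end{corollary}

The proof decomposes $\Lambda$ over boxes adapted to the contact form $\omega$ and converts the sum over boxes into a problem on incidences between points and curves. Its one deep input is the Furstenberg set theorem of Orponen--Shmerkin \cite{OS} and Ren--Wang \cite{RW}, in the curvilinear form of Orponen, Py\"or\"al\"a and Yi \cite{OPY}. The idea of recording an incidence configuration by a limiting submodular function of three scales is due to Cohen, Pohoata and Zakharov \cite{CPZ}. Lemma \ref{propagate} is modelled on the two-ends Furstenberg inequality of Wang and Wu \cite{WW}; see also \cite{OWY}. The additional feature here is that the uncertainty principle confines the scales to a quadrilateral, and the incidence argument has to be reflected at two of its sides.

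\section{Notation and preliminaries}\label{prelim}

By conjugation we may take $\lambda$ positive and large. Throughout,
\[
N=\lambda^{1/3}.
\]
By a partition of unity we may assume that $\chi$ is supported in a small ball $U$, and that \eqref{nondeg} holds on a large multiple of $U$.

\subsection{Boxes}
For $\{i,j,k\}=\{1,2,3\}$ put
\[
\xi_i=\phi_i,\qquad s_i=\phi_{ii}-\phi_{ij}\phi_{ik}/\phi_{jk},\qquad\kappa=\phi_{12}\phi_{23}\phi_{31}.
\]
A direct computation gives
\begin{equation}\label{ident}
d\xi_i-s_i\,dx_i=\phi_{ij}\phi_{ik}\,\omega,\qquad\sum_{l,m}\phi_{lm}y_ly_m=\sum_ls_ly_l^2+\kappa\,\omega(\boldsymbol y)^2.
\end{equation}
By the first identity and \eqref{nondeg}, $(x_i,\xi_i,s_i)$ is a coordinate system.

Fix an ordered pair $(i,j)$. Since $\phi_{ik}\neq0$, we may also use the coordinates $(x,y,z)=(x_i,x_j,\xi_i)$. In these, $s_i=s(x,y,z)$ with $\partial_ys\ne0$. For $q=(x,y,z)$ let $\zeta_q$ solve $\zeta'(t)=s(t,y,\zeta(t))$, $\zeta(x)=z$. If $\bar q=(\bar x,\bar y,\bar z)$ is another point, then $g=\zeta_{\bar q}-\zeta_q$ satisfies, pointwise,
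\begin{equation}\label{ode}
|g|+|g'|\sim|g|+|\bar y-y|,\qquad|g''|\lesssim|g|+|g'|.
\end{equation}
Let $\cD=\{(u,v,w):0\le u,v\le\frac32,\ 0\le w\le\min(2,u+v)\}$. The \emph{box} of type $(u,v,w)\in\cD$ about $q$ is
\[
\{\bar q:\ |\bar x-x|\le N^{-u},\ |\bar y-y|\le N^{-v},\ |\bar z-\zeta_q(\bar x)|\le N^{-w}\}.
\]
If $\bar q$ lies in this box, then \eqref{ode} and Gronwall's inequality give $|g|\lesssim N^{-w}+N^{-u-v}\lesssim N^{-w}$ within distance $O(N^{-u})$ of $x$. Hence intersecting boxes of one type are comparable.

We partition space into \emph{cells} of type $(u,v,w)$ by cutting $x$, $y$, and the value of $\zeta_q$ at a fixed point of each $x$-interval, into intervals of lengths $N^{-u},N^{-v},N^{-w}$. A cell lies in a bounded dilate of the box about any of its points, and such a dilate meets $O(1)$ cells.

Exchanging $i$ with $j$ and $u$ with $v$ produces comparable boxes. Indeed, let $\Gamma_i$ be the curve through $q$ on which $x_i$ and $\xi_i$ are constant. By \eqref{ident}, the surface $\{\bar z=\zeta_q(\bar x)\}$ contains $\Gamma_i$ and $\Gamma_j$, and so does its analogue for the pair $(j,i)$. Both surfaces are smooth graphs over $(x_i,x_j)$. They agree when $\bar x=x$ or $\bar y=y$, so they differ by $O(|\bar x-x||\bar y-y|)$.

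Boxes of type $(1,1,2)$ are comparable to $\{|\bar q-q|\le N^{-1},\ |\omega_q(\bar q-q)|\le N^{-2}\}$ for every pair. Their volume is about $N^{-4}$.

\subsection{Profiles}
Let
\[
\Omega=\{(u,v):u,v\ge0,\ 2u+v\le3,\ u+2v\le3\}.
\]
We call the side $2u+v=3$ of $\Omega$ the \emph{edge}. There a box of type $(u,v,u+v)$ projects to a region of area $\lambda^{-1}$ in the $(x_i,\xi_i)$-plane.

Consider a function $H$ on $\cD$ and functions $A,B,D,\tilde D$ on $[0,\frac32]$. Write
\[
h(u,v)=H(u,v,u+v),\qquad M(u,v)=h(u,v)-B(v)+D(v).
\]
A \emph{triangle} is a triple $(u,v;\tau)$ with $\tau>0$ and $(u,v),(u+\tau,v),(u,v+\tau)\in\Omega$. Given a triangle, we put $w=u+v+\tau$ and, for $0\le t\le\tau$,
\begin{align*}
X(t)&=H(u+t,v+\tau,w)-H(u,v+\tau,w),\\
Y(t)&=H(u+\tau,v+t,w)-H(u+\tau,v,w).
\end{align*}
We call $(H,A,B,D,\tilde D)$ a \emph{profile} if the following conditions hold both for it and for its mirror image $(H(v,u,w),B,A,\tilde D,D)$.
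\begin{enumerate}[(P1)]
\item $H(0,0,0)=0$, $H$ is nondecreasing and $1$-Lipschitz in each variable, and
\[
H(\ba\vee\bb)+H(\ba\wedge\bb)\le H(\ba)+H(\bb)\quad\text{whenever }\ba,\bb,\ba\wedge\bb\in\cD.
\]
The functions $B,D$ are nondecreasing and Lipschitz, $B(0)=0\le D(0)$, and $D$ is constant on $[1,\frac32]$.
\item $H(u,v',w)-H(u,v,w)\ge B(v')-B(v)$ if $(u,v,w)\in\cD$, $v\le v'$ and $2w\le3+v$.
\item $h(u,0)\ge u-D(0)$.
\item If $(u,v)$ is on the edge and $0\le2t\le v$, then
\[
M(u,v)\ge M(u+t,v-2t)+t-2\big(A(u+t)-A(u)\big).
\]
\item Let $a\in(0,1]$ and $b\in[0,2]$. If a triangle satisfies $X(t)\ge at$ and $h(u,v+t)-h(u,v)\ge bt$ for $0\le t\le\tau$, then
\[
h(u+\tau,v)-h(u,v)\ge X(\tau)+\min\{b,\tfrac{a+b}2,1\}\,\tau.
\]
\end{enumerate}

In the application, $N^{H}$ counts the cells that contribute to $\Lambda$, and $N^{-M}$ bounds the relevant $L^2$ mass of $f_i$ in a cell. The functions $A$ and $B$ measure the branching in $x$ and $y$ that survives conditioning on the other variables, and $D$ records mass that is lost. The central step of the paper is the following lemma, in which $\sigma_+=\max(\sigma,0)$.

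\begin{lemma}\label{key}
Given a profile, put $h_0=h(1,1)$ and
\[
\delta=D(0),\qquad\sigma=B(1)-D(1)+D(0),\qquad\rho=\sigma-\tfrac13\delta.
\]
Let $\tilde\delta,\tilde\sigma,\tilde\rho$ be the same quantities for the mirror image. Then
\begin{enumerate}[\rm(a)]
\item $h_0\ge1+\rho+\tilde\rho+\min(\rho,\tilde\rho)$;
\item $h_0\ge2\sigma+2\tilde\sigma$ if $\sigma>0$ and $\tilde\sigma>0$;
\item $h_0\ge1+2\sigma_+-\delta$;
\item $h_0\ge\sigma_+$ and $h_0\ge\frac12+\sigma_+-\frac12\tilde\delta$.
\end{enumerate}
\end{lemma}

\subsection{The Furstenberg set theorem}
Write $|P|_r$ for the $r$-covering number of a subset $P$ of a metric space. We call $P$ an $(r,a,C)$-set if $|P\cap Q|_r\le CR^a|P|_r$ for every ball $Q$ of radius $R\in[r,1]$. A family $\mathcal L\subset C^2[-2,2]$ is $C_0$-\emph{transversal} if $\|f-g\|_{C^2}\le C_0\inf(|f-g|+|f'-g'|)$ for all $f,g\in\mathcal L$.

\begin{theoremB}[{\cite[Theorem 1.11]{OPY}}]
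Given $a\in(0,1]$, $b\in[0,2]$ and $C_0,\varepsilon>0$, there is $\varepsilon'>0$ such that the following holds for all small dyadic $r$. Let $\mathcal L$ be a nonempty $C_0$-transversal $(r,b,r^{-\varepsilon'})$-set in the unit ball of $C^2[-2,2]$. For $f\in\mathcal L$ let $\mathcal P(f)$ be an $(r,a,r^{-\varepsilon'})$-set of at least $n\ge1$ dyadic $r$-squares in $[-1,1]^2$ meeting the graph of $f$. Then
\[
\#\bigcup_{f\in\mathcal L}\mathcal P(f)\ge n\,r^{\varepsilon-\min\{b,(a+b)/2,1\}}.
\]
\end{theoremB}

Section \ref{POL} proves Lemma \ref{key} from the definition of a profile alone. Section \ref{single} reduces $\Lambda$ to a sum over boxes and analyzes one term. Section \ref{sum} builds profiles from that sum and estimates it. Section \ref{final} proves the theorem and its corollaries.

\section{Proof of Lemma \ref{key}}\label{POL}

By (P2) with $w=0$, the functions $A$ and $B$ are $1$-Lipschitz. Also by (P2), every triangle satisfies
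\begin{equation}\label{XY}
X(t)\ge A(u+t)-A(u),\qquad Y(t)\ge B(v+t)-B(v).
\end{equation}
The inequality in (P1) says that an increment of $H$ in one variable can only decrease when the other variables increase. We refer to this as submodularity.

\subsection{Growth in a triangle}

\begin{lemma}\label{growth}
Suppose that a triangle satisfies $X(t)\ge at$ and $Y(t)\ge bt$ on $[0,\tau]$, with $a,b\in(0,1]$. Then for $0\le t\le\tau$,
\begin{align*}
h(u+t,v)-h(u,v)&\ge X(t)+\min(1,a+b)\,t,\\
h(u,v+t)-h(u,v)&\ge Y(t)+\min(1,a+b)\,t.
\end{align*}
\end{lemma}

\begin{proof}
Let $\theta$ be the largest number that can replace $\min(1,a+b)$ in both inequalities. Submodularity gives $\theta\ge0$. It also shows that the functions $X,Y$ of a smaller triangle $(u,v;t)$ dominate those of $(u,v;\tau)$. Apply (P5) to each smaller triangle with the exponents $a$ and $b+\theta$, and apply its mirror image with $b$ and $a+\theta$. We obtain
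\[
\theta\ge\min\{a+\theta,\ b+\theta,\ \tfrac12(a+b+\theta),\ 1\},
\]
which forces $\theta\ge\min(1,a+b)$.
\end{proof}

Let $\cS$ be the support of the measure $dB$.

\begin{lemma}\label{double}
Let $v\in\cS$, $0\le u\le u'$ and $(u',v)\in\Omega$. Let $g=A$, or let $g=H(\cdot,v',w')$, where $v'>v$, $w'\ge u'+v$ and $(u,v',w')\in\cD$. Then
\[
h(u',v)-h(u,v)\ge2\big(g(u')-g(u)\big).
\]
\end{lemma}

\begin{proof}
The points where $B'>0$ are dense in $\cS$. By continuity, after decreasing $u'$ slightly, we may assume $B'(v)>0$. Let $u''\in(u,u')$ be a point where $g$ and $h(\cdot,v)$ are differentiable. For small $\tau$ the triangle $(u'',v;\tau)$ has $X(t)\ge g(u''+t)-g(u'')$, by \eqref{XY} or by submodularity. It also has $Y(t)\ge\frac12B'(v)t$. If $g'(u'')>0$, then Lemma \ref{growth} and $g'\le1$ give $\partial_uh(u'',v)\ge2g'(u'')$. This is trivial if $g'(u'')=0$. Now integrate in $u''$.
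\end{proof}

We record two inequalities for $M$. If $(u,v)$ is on the edge, $v_1\in\cS$ and $v_1\le v$, then (P4) and Lemma \ref{double} with $g=A$ give
\begin{equation}\label{reflect}
M(u,v)\ge M(u,v_1)+\tfrac12(v-v_1).
\end{equation}
If $t\ge0$ and $(u,v),(u+t,v-t)\in\Omega$, then (P2) and the monotonicity of $D$ give
\begin{equation}\label{anti}
M(u,v)\ge M(u+t,v-t)-\big(H(u+t,v,u+v)-h(u,v)\big).
\end{equation}

\subsection{Propagation across scales}

\begin{lemma}\label{propagate}
Fix $\bar u\ge0$ and let $c(v)=\min\{M(u,v)-u:\ u\ge\bar u,\ (u,v)\in\Omega\}$. If $v_0\in\cS$, $v\ge v_0$ and $(\bar u,v)\in\Omega$, then
\[
c(v)-c(v_0)\ge\tfrac12(v-v_0)+\tfrac12\big(B(v)-B(v_0)\big).
\]
\end{lemma}

\begin{proof}
The function $c$ is Lipschitz. We first show that
\begin{equation}\label{gap}
c(v_2)\ge c(v_1)+\tfrac12(v_2-v_1)\qquad\text{if }v_1\in\cS\text{ and }v_2>v_1.
\end{equation}
Let $u$ attain the minimum at $v_2$. Follow the line $(u+t,v_2-t)$, $t\ge0$, until it reaches the level $v_1$ or the edge, at a point $(u',v')$. Apply \eqref{anti}, and then Lemma \ref{double} at the level $v_1$ with $g=H(\cdot,v_2,u+v_2)$. This yields
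\[
M(u,v_2)\ge M(u',v')-\tfrac12\big(M(u',v_1)-M(u,v_1)\big).
\]
We have $M(u',v')\ge M(u',v_1)+\frac12(v'-v_1)$, trivially if $v'=v_1$ and by \eqref{reflect} otherwise. Therefore
\[
M(u,v_2)\ge c(v_1)+\tfrac12(u+u')+\tfrac12(v'-v_1)=c(v_1)+u+\tfrac12(v_2-v_1),
\]
which is \eqref{gap}.

Next we show that
\begin{equation}\label{deriv}
c'(v)\ge\tfrac12\big(1+B'(v)\big)
\end{equation}
at each $v\in\cS$ interior to the domain of $c$ where both derivatives exist. If $B'(v)=0$, this follows from \eqref{gap}. Suppose $b=B'(v)>0$. Let $u$ attain the minimum at $v$, and fix $a\in(\frac{1-b}2,1]$. For small $t$ put
\[
g(t)=\begin{cases}A(u+t)-A(u)&\text{if $(u,v)$ is on the edge,}\\ H(u+t,v,u+v)-h(u,v)&\text{otherwise.}\end{cases}
\]
Suppose first that $g(t)\le at$ for arbitrarily small $t>0$. On the edge, (P4) gives $c(v)\ge c(v-2t)+2(1-a)t$ for such $t$. Off the edge, \eqref{anti} gives $c(v)\ge c(v-t)+(1-a)t$. In either case $c'(v)\ge1-a$.

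Suppose instead that $g(t)>at$ for all small $t>0$. Choose $b'\in(0,b)$ with $a+b'\ge\frac{1+b}2$. For small $\tau$, let $v'$ minimize $B(y)-b'y$ over $y\in[v-\tau,v-\frac\tau2]$. Since $B'(v)>b'$, we have $v'=v-\tau+o(\tau)$. The triple $(u,v';v-\frac\tau2-v')$ is a triangle, even when $(u,v)$ is on the edge. It satisfies $Y(t)\ge b't$ by \eqref{XY}, and $X(t)\ge g(t)\ge at$ by \eqref{XY} or submodularity. Lemma \ref{growth} and \eqref{XY} now give
\[
M(u,v-\tfrac\tau2)-M(u,v-\tau)\ge\tfrac{1+b}2\cdot\tfrac\tau2-o(\tau).
\]
Summing over $\tau,\tau/2,\tau/4,\dots$ shows that $c(v)\ge c(v-\tau)+\frac{1+b}2\tau-o(\tau)$.

Thus $c'(v)\ge\min(1-a,\frac{1+b}2)$ in all cases. Letting $a\downarrow\frac{1-b}2$ proves \eqref{deriv}. To finish, integrate \eqref{deriv} over $\cS\cap[v_0,v]$ and apply \eqref{gap} on each component of $(v_0,v)\setminus\cS$. The function $B$ is constant on each such component, and its left endpoint lies in $\cS$.
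\end{proof}

From now on let $v_1=\min\cS$, with $v_1=\frac32$ if $\cS$ is empty. Define $u_1$ in the same way from $A$. By (P3), $M(u,v)\ge u$ for $v\le v_1$. So Lemma \ref{propagate} with $\bar u=0$, and its mirror image, give on all of $\Omega$
\begin{equation}\label{global}
\begin{aligned}
\Phi(u,v)&:=h(u,v)-u-\tfrac12v-\tfrac32B(v)\ \ge\ -\tfrac12v_1-D(1),\\
\tilde\Phi(u,v)&:=h(u,v)-v-\tfrac12u-\tfrac32A(u)\ \ge\ -\tfrac12u_1-\tilde D(1).
\end{aligned}
\end{equation}

\subsection{Proof of (a)}
Let $\Xi=h-3A(u)-3B(v)$. Fix $\varepsilon>0$, and let $P=(u_0,v_0)$ maximize $\Xi+\varepsilon(u+v)$ over $\Omega$. Comparing with $(u_1,0)$ and $(0,v_1)$ and using (P3), we find
\begin{equation}\label{Xi}
\Xi(P)\ge\max(u_1-\delta,\ v_1-\tilde\delta)-2\varepsilon.
\end{equation}
By symmetry we may assume $u_0\ge v_0$. Let $P^*=(u^*,v^*)$ be the point of the edge with $u^*=\max(1,u_0)$, so that $v^*\ge v_0$. Let $\Delta$ denote the increment of a function from $P$ to $P^*$. We claim that
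\begin{equation}\label{step}
\Delta h\ge\tfrac12(\Delta u+\Delta v)+\tfrac32(\Delta A+\Delta B)-\Delta D.
\end{equation}

If $P$ is on the edge, then $P=P^*$ and there is nothing to prove. Otherwise $(u_0,v_0;\tau)$, with $\tau=\frac12(3-v_0)-u_0$, is a triangle. By maximality,
\[
0\le h(u_0+t,v_0)-h(P)\le3\big(A(u_0+t)-A(u_0)\big)-\varepsilon t\qquad(0\le t\le\tau),
\]
and the same holds in the $v$ direction with $B$. Let $a$ be the infimum over $0<t\le\tau$ of the two quotients $(A(u_0+t)-A(u_0))/t$ and $(B(v_0+t)-B(v_0))/t$. Then $a\ge\varepsilon/3$. Comparing these upper bounds with Lemma \ref{growth} and \eqref{XY} gives $2a\ge\min(1,2a)+\varepsilon$. Hence $a>\frac12$. In particular $v_0\in\cS$, and Lemma \ref{growth} gives
\[
h(u_0+t,v_0)-h(P)\ge t+A(u_0+t)-A(u_0)\qquad(0\le t\le\tau).
\]
Apply Lemma \ref{propagate} with $\bar u=u^*$. The last inequality shows that $c(v_0)\ge M(P)-u_0+\Delta A$. Consequently
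\[
\Delta M\ge\Delta u+\Delta A+\tfrac12\Delta v+\tfrac12\Delta B.
\]
Since $\Delta A\le\Delta u$, this proves \eqref{step}.

Write $e=D(1)-D(0)$ and $\tilde e=\tilde D(1)-\tilde D(0)$.

\emph{Case 1: $u_0\le1$.} Here $P^*=(1,1)$. By \eqref{step}, the function
\[
\tfrac13(\Xi+\Phi+\tilde\Phi)=h-\tfrac12(u+v)-\tfrac32(A+B)
\]
drops by at most $e$ from $P$ to $P^*$. Bound it at $P$ by \eqref{global} and \eqref{Xi}, replacing the maximum in \eqref{Xi} by an average. The result is
\[
h_0\ge1+\tfrac32\big(A(1)+B(1)\big)-\tfrac12(\delta+\tilde\delta)-\tfrac43e-\tfrac13\tilde e-\varepsilon\ge1+\tfrac32(\rho+\tilde\rho)-\varepsilon.
\]

\emph{Case 2: $u_0>1$.} Here $\Delta u=\Delta A=0$. By \eqref{global} and \eqref{Xi},
\[
\Xi(P)+2\tilde\Phi(P')\ge L:=-\delta-2\tilde D(1)-2\varepsilon\qquad\text{for all }P'\in\Omega.
\]
Put $\theta=\frac12\Delta v-\frac32\Delta B$. Then \eqref{step} gives $\Delta\Xi\ge\theta-\Delta D$ and $\Delta\tilde\Phi\ge-\theta-\Delta D$. Take $P'=P^*$ if $\theta\ge0$, and $P'=P$ if $\theta<0$. Either way, $G=\frac13(\Xi+2\tilde\Phi)$ satisfies $G(P^*)\ge\frac13L-\Delta D$.

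On the edge we have $G+D=M-2A-(u+v)+1$, and by (P4) this is nondecreasing in $v$. Hence $G(1,1)\ge\frac13L-e$. Since $G(1,1)=h_0-1-2A(1)-B(1)$, it follows that $h_0\ge1+\rho+2\tilde\rho-\varepsilon$.

In both cases $h_0\ge1+\rho+\tilde\rho+\min(\rho,\tilde\rho)-\varepsilon$, and (a) follows.

\subsection{Proofs of (b), (c) and (d)}
Note that $\sigma>0$ implies $0<B(1)\le1-v_1$.

For (b), let $u_2\le1$ be the least point with $A(u_2)=A(1)$. It lies in the support of $dA$. Lemma \ref{double} gives $h(u_2,v_1)\ge2A(1)$, and its mirror image gives $h(u_2,1)-h(u_2,v_1)\ge2B(1)$. Add these inequalities.

For (c), use \eqref{global} at $(1,1)$ if $\sigma>0$, and (P3) otherwise.

For (d), (P2) gives $h_0\ge B(1)\ge\sigma_+$. For $v\le1$, the mirror image of (P3) gives $h(1,v)\ge\max(0,v-\tilde\delta)\ge\frac12(v-\tilde\delta)$. Taking $v=1$ settles the case $\sigma\le0$. If $\sigma>0$, then \eqref{reflect} at $(1,1)$ gives
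\[
h_0\ge\sigma+h(1,v_1)+\tfrac12(1-v_1)\ge\sigma+\tfrac12-\tfrac12\tilde\delta.
\]
This completes the proof of Lemma \ref{key}.

\section{Estimates on a single box}\label{single}

Fix a smooth $\eta\ge0$ with $\eta(0)>0$, supported in a sufficiently small neighborhood of $0$. For $q\in U$ define
\begin{gather*}
\Psi_{j,q}(x)=\eta\big(N(x-q_j)\big)\,e^{-i\lambda[\xi_j(q)(x-q_j)+\frac12s_j(q)(x-q_j)^2]},\\
F_jf(q)=N^{1/2}|\langle f,\Psi_{j,q}\rangle|.
\end{gather*}
Call $E\subset U$ \emph{separated} if it has at most one point in each cell of type $(1,1,2)$ for the pair $(1,2)$.

\begin{lemma}\label{reduce}
For large $\lambda$,
\[
|\Lambda(\bff)|\lesssim\lambda^{-2/3}\sup\sum_{q\in E}\prod_{j=1}^3F_j(e^{i\theta_jx}f_j)(q),
\]
where the supremum is over $\boldsymbol\theta\in\R^3$ and separated sets $E$.
\end{lemma}

\begin{proof}
For $\bx$ near the support of $\chi$, substitute $q=\bx-\boldsymbol z/N$. Taylor's formula and \eqref{ident} give
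\[
\int_Ue^{i\lambda\phi(q)}\prod_j\overline{\Psi_{j,q}(x_j)}\,dq=N^{-7/2}a_\lambda(\bx)e^{i\lambda\phi(\bx)},
\]
where
\begin{equation}\label{amp}
a_\lambda(\bx)=N^{1/2}\int e^{-\frac i2N\kappa(\bx)\omega_{\bx}(\boldsymbol z)^2}e^{iR(\bx,\boldsymbol z,1/N)}\prod_j\eta(z_j)\,d\boldsymbol z.
\end{equation}
Here $R$ is real, smooth up to $1/N=0$, and $O(|\boldsymbol z|^3)$. By the choice of $\eta$ we have $|R|\le\frac12$ on the support of the integrand.

Replace $z_3$ by the variable $|\kappa(\bx)|^{1/2}\omega_{\bx}(\boldsymbol z)$. The large phase is then independent of $\bx$. Stationary phase in this variable shows that $a_\lambda$ is bounded in $C^\infty$ and that $|a_\lambda|\gtrsim1$. Hence $\chi/a_\lambda=\int e^{i\boldsymbol\theta\cdot\bx}b_\lambda(\boldsymbol\theta)\,d\boldsymbol\theta$ with $\|b_\lambda\|_1\lesssim1$, and
\[
\Lambda(\bff)=N^{7/2}\int b_\lambda(\boldsymbol\theta)\int_Ue^{i\lambda\phi(q)}\prod_j\langle e^{i\theta_jx}f_j,\Psi_{j,q}\rangle\,dq\,d\boldsymbol\theta.
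\]
Each cell has volume $O(N^{-4})$, and $N^{7/2-3/2-4}=\lambda^{-2/3}$.
\end{proof}

We next trace a large value of $F_jf(q)$ down to shorter wave packets. Fix an integer $K$ and a small $\alpha>0$. For $0\le k\le K$ put
\[
u_k=1+\frac k{2K},\qquad v_k=1-\frac kK,\qquad w_k=u_k+v_k=3-u_k,
\]
so that $(u_k,v_k)$ runs along the edge. Fix a real $\beta\in C_c^\infty(-1,1)$ with $\sum_{n\in\Z}\beta^2(x-n)=1$. A \emph{packet of level $k$} is a triple $T=(x_T,\xi_T,s_T)$ in $N^{-u_k}\Z\times\pi N^{-w_k}\Z\times N^{-v_k}\Z$. To it we associate
\[
\psi_T(x)=2^{-1/2}N^{u_k/2}\beta\big(N^{u_k}(x-x_T)\big)e^{-i\lambda[\xi_T(x-x_T)+\frac12s_T(x-x_T)^2]}
\]
and $c_T=\langle f,\psi_T\rangle$. By Fourier series, the $\psi_T$ of a fixed level and a fixed slope $s_T$ form a Parseval frame of $L^2(\R)$.

For $T'$ of level $k-1$, let $R(T')=(x_{T'},\bar\xi,s_{T'})$, where $\bar\xi$ is $\xi_{T'}$ rounded down to $N^{-w_k}\Z$. For $R=R(T')$ and dyadic $\varrho$, let $\cN(R,\varrho)$ be the set of packets $T$ of level $k$ such that $\varrho\le|c_T|<2\varrho$, the slope $s_T$ is $s_{T'}$ rounded down to $N^{-v_k}\Z$, and
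\begin{equation}\label{near}
|x_T-x_{T'}|\le2N^{-u_{k-1}},\qquad|\xi_T-\bar\xi-s_{T'}(x_T-x_{T'})|\le N^{\alpha-w_k}.
\end{equation}
This set has $O(N^{\alpha+1/(2K)})$ elements.

\begin{lemma}\label{descent}
Let $\|f\|_2\le1$, and let $N$ be large in terms of $K$, $\alpha$ and a constant $L$. To each $T'$ of level $k-1$ with $|c_{T'}|\ge N^{-L}$ one can assign a dyadic $\varrho(T')$ with the following property. For any $R$ and $\varrho$, with $n=\#\cN(R,\varrho)$, the packets $T'$ having $R(T')=R$ and $\varrho(T')=\varrho$ satisfy
\[
|c_{T'}|\lesssim(\log N)\,N^{-1/(4K)}\,n\varrho,\qquad\sum_{T'}|c_{T'}|^2\lesssim(\log N)^2\,n\varrho^2.
\]
\end{lemma}

\begin{proof}
Expand $f$ in the frame of level $k$ with the rounded slope. The product $\langle\psi_T,\psi_{T'}\rangle$ vanishes unless the first condition in \eqref{near} holds. Since $\lambda|s_T-s_{T'}|N^{-2u_k}\le1$, integration by parts bounds it, for any $l$, by
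\[
C_lN^{-1/(4K)}\big(1+N^{w_k}|\xi_T-\xi_{T'}-s_{T'}(x_T-x_{T'})|\big)^{-l}.
\]
So the packets violating \eqref{near}, and those with $|c_T|<N^{-L-2}$, contribute at most $|c_{T'}|/2$ to $c_{T'}$. By pigeonholing there is $\varrho=\varrho(T')$ with
\[
|c_{T'}|\lesssim(\log N)|\langle f_{R,\varrho},\psi_{T'}\rangle|,\qquad f_{R,\varrho}=\sum_{T\in\cN(R,\varrho)}c_T\psi_T.
\]
The first estimate follows from the triangle inequality. The second follows from Bessel's inequality, because these $T'$ have a common slope and $\|f_{R,\varrho}\|_2^2\le4n\varrho^2$.
\end{proof}

The same expansion, with $\Psi_{i,q}$ in place of $\psi_{T'}$, shows that if $F_if(q)\ge N^{-L}$, then some packet $T$ of level $0$ satisfies
\begin{equation}\label{start}
\begin{gathered}
|c_T|\gtrsim N^{-\alpha}F_if(q),\qquad|x_T-q_i|+|s_T-s_i(q)|\lesssim N^{-1},\\
|\xi_T-\xi_i(q)-s_i(q)(x_T-q_i)|\le N^{\alpha-2}.
\end{gathered}
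\end{equation}

\section{Summation over the boxes}\label{sum}

Let $\mathcal F_\lambda f(\xi)=(\lambda/2\pi)^{1/2}\int e^{i\lambda x\xi}f(x)\,dx$. For $d\ge0$, let $\cG(d)$ consist of those $f$ with $\|f\|_2^2\le N^{-d}$ such that $\|f\|_\infty\le1$ or $\|\mathcal F_\lambda f\|_\infty\le1$. This class is invariant under modulation. The second alternative is needed only for Corollary \ref{web}.

\begin{lemma}\label{summation}
Let $(t_1,t_2,t_3;\gamma)$ be one of
\begin{equation}\label{vertices}
(\tfrac13,\tfrac13,\tfrac13;\tfrac56),\qquad(\tfrac12,\tfrac12,\tfrac12;\tfrac23),\qquad(\tfrac12,\tfrac12,\tfrac14;\tfrac34).
\end{equation}
If $E$ is separated and $f_j\in\cG(d_j)$ with $0\le d_j\le L$, then
\[
\lambda^{-2/3}\sum_{q\in E}\prod_jF_jf_j(q)\le C_{\varepsilon,L}\,\lambda^{-\gamma+\varepsilon}N^{-\sum_jt_jd_j}.
\]
\end{lemma}

Suppose that this fails for some $\varepsilon$ along a sequence $N\to\infty$. We pass to subsequences freely, so we may assume that the $d_j$ converge; we denote the limits again by $d_j$. We have $\#E\lesssim N^4$ and $F_jf_j\lesssim1$. We can therefore discard the points where some $F_jf_j$ is below a large negative power of $N$. After pigeonholing, we may assume that
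\[
\#E=N^{h_0+o(1)},\qquad(F_jf_j)^2=N^{S_j-h_0+o(1)}\ \text{ on }E,
\]
for some constants $h_0,S_j$. The sum over $E$ is then $N^{(S_1+S_2+S_3-h_0)/2+o(1)}$. We reach a contradiction once we prove the three inequalities
\begin{equation}\label{goal}
\begin{gathered}
h_0\ge1+\sum_j(S_j+\tfrac23d_j),\qquad h_0\ge\sum_j(S_j+d_j),\\
h_0\ge\tfrac12+\sum_j(S_j+d_j)-\tfrac12d_3.
\end{gathered}
\end{equation}

\subsection{Random chains of packets}
Take $\alpha=K^{-3}$. Let $K\to\infty$ so slowly with $N$ that Lemma \ref{descent} applies, and that all factors $C_K(\log N)^{C_K}$ below are at most $N^\alpha$. The symbol $\lessapprox$ hides a factor $N^{O(\alpha)}$. One random variable \emph{determines} another if each value of the first is compatible with $\lessapprox1$ values of the second.

Choose $q\in E$ uniformly. For each $i$, let $T^i_0$ be a packet for $f_i$ as in \eqref{start}. Given $T'=T^i_{k-1}$, choose $T^i_k$ uniformly from $\cN(R(T'),\varrho(T'))$, using fresh randomness at each step. By Lemma \ref{descent}, one step reduces the coefficient by a factor $\lessapprox N^{1/(4K)}$, so all coefficients stay above a fixed power of $N$.

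Fix an ordered pair $(i,j)$ and write $T_k=T^i_k$. Let $\hat q=\hat q^{\,ij}$ be the point with coordinates
\[
x=x_{T^i_K},\qquad y=x_{T^j_K},\qquad z=\zeta_q(x).
\]
It lies in an $N^{O(\alpha)}$-dilate of the box of type $(1,1,2)$ about $q$. By Section \ref{prelim}, the points $\hat q^{\,ij}$ and $\hat q^{\,ji}$ are at distance $\lessapprox N^{-2}$. Their cells of types $(u,v,w)$ and $(v,u,w)$, for the respective pairs, therefore determine each other.

Put $\ell(t)=\xi_i(q)+s_i(q)(t-q_i)$. Induction using \eqref{near} and \eqref{start} gives
\[
|x_{T_k}-x|\lessapprox N^{-u_k},\qquad|s_{T_k}-s_i(q)|\lessapprox N^{-v_k},\qquad|\xi_{T_k}-\ell(x_{T_k})|\lessapprox N^{-w_k}.
\]
Moreover $|z-\ell(x)|\lessapprox N^{-2}$ and $|s_i(\hat q)-s_i(q)|\lessapprox N^{-1}$. The curves $\zeta$ are within $O(N^{-2})$ of their tangent lines on intervals of length $N^{-1}$, and $\partial_ys\ne0$. It follows that
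\begin{equation}\label{equiv}
T_k\text{ and the cell of $\hat q$ of type }(u_k,v_k,w_k)\text{ determine each other.}
\end{equation}
For $k=0$, these also determine $q$ and are determined by it.

Now list the dyadic sizes of the following random quantities:
\begin{itemize}
\item all the coefficients $|c_{T^i_k}|$;
\item the cardinalities of the sets from which the $T^i_k$, $k\ge1$, were drawn;
\item for each pair and each type in $\cD\cap(2K)^{-1}\Z^3$, the probability of the cell containing $\hat q^{\,ij}$.
\end{itemize}
Every outcome has probability at least $N^{-O(1)}$, so each entry takes $O(\log N)$ values. We condition on the most likely list, an event of probability at least $N^{-\alpha}$. From now on all probabilities refer to the conditioned measure, and $\Ent$ denotes Shannon entropy divided by $\log N$.

Along a subsequence, the entropy of the cell of $\hat q$ of type $\ba$ converges uniformly on $\cD$ to a function $H(\ba)$. Indeed, a cell determines the coarser cells, and increasing one scale parameter by $t$ splits it into $O(N^t)$ parts. Cells of types $\ba$ and $\bb$ jointly determine the cell of type $\ba\vee\bb$, so submodularity of entropy gives the assertions about $H$ in (P1). We also have $h(1,1)=h_0$. The conditioning ensures that, uniformly in $\ba$,
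\begin{equation}\label{uniform}
\begin{gathered}
\text{each cell of type $\ba$ has probability at most }N^{-H(\ba)+o(1)},\\
\text{and at most }N^{H(\ba)+o(1)}\text{ such cells have positive probability.}
\end{gathered}
\end{equation}

Write $|c_{T_k}|^2\sim N^{-m_k}$, and let $N^{\nu_k}$ be the dyadic size of the set from which $T_k$ was drawn. Let $Z$ consist of $T_{k-1}$ together with any of $q,T_0,\dots,T_{k-2}$ and the other two chains. Then
\begin{equation}\label{fresh}
\Ent(T_k\mid Z)=\nu_k+O(\alpha).
\end{equation}
The upper bound is a count of possible values. For the lower bound, $T_k$ was uniform given $Z$ before the conditioning. The conditioned measure has relative entropy at most $\alpha\log N$ with respect to the original one, and by the chain rule this bounds the loss of conditional entropy.

\subsection{The functions $A$, $B$ and $D$}
Put
\[
b_k=\Ent(s_{T_{k-1}}\mid T_k),\qquad e_k=\Ent(T_{k-1})-\Ent(T_k)-b_k.
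\]
The pair $(T_k,s_{T_{k-1}})$ determines $R(T_{k-1})$. Given $R(T_{k-1})$, the second estimate of Lemma \ref{descent} leaves $\lessapprox N^{\nu_k+m_{k-1}-m_k}$ choices of $T_{k-1}$. Hence, up to $O(\alpha)$,
\[
\Ent(T_{k-1})+\nu_k=\Ent(T_{k-1},T_k)\le\Ent(T_k)+b_k+\nu_k+m_{k-1}-m_k.
\]
Together with the first estimate of that lemma, this gives
\begin{equation}\label{mass}
m_{k-1}-m_k\ge\max\Big(e_k,\ \frac1{2K}-2\nu_k\Big)-O(\alpha).
\end{equation}

Define $B(0)=0$, $D(0)=m_K-\Ent(T_K)$, and
\begin{gather*}
B(v_{k-1})-B(v_k)=b_k,\qquad A(u_k)-A(u_{k-1})=\nu_k,\\
D(v_{k-1})-D(v_k)=\Big(\frac1{2K}-2\nu_k-e_k\Big)_+.
\end{gather*}
Thus the $i$th chain defines $B$ and $D$ on $[0,1]$, and the increments of $A$ on $[1,\frac32]$. In the same way, the $j$th chain defines $A$ and $\tilde D$ on $[0,1]$, and the increments of $B$ on $[1,\frac32]$. We extend $D$ and $\tilde D$ as constants on $[1,\frac32]$. All increments are nonnegative and $O(1/K)$, so we may interpolate linearly and pass to uniform limits. The pair $(j,i)$ gives the mirror image of the pair $(i,j)$. We now check the remaining conditions for a profile.

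\emph{Condition (P4).} The increment of $M$ from $(u_k,v_k)$ to $(u_{k-1},v_{k-1})$, before passage to the limit, is the maximum in \eqref{mass} up to $O(\alpha)$. Summing in $k$ gives (P4). It also gives $M(1,1)\le\lim m_0\le h_0-S_i$, by \eqref{mass} and \eqref{start}. That is,
\begin{equation}\label{S}
S_i\le B(1)-D(1).
\end{equation}

\emph{Condition (P3).} The slope $s_{T_K}$ is a bounded integer. A cell of type $(u,0,u)$ confines $(x_{T_K},\xi_{T_K})$ to a square of side $\lessapprox N^{-u}$. For a packet $T$ of level $K$ and bounded slope, $\psi_T$ is supported within $N^{-3/2}$ of $x_T$, and $\mathcal F_\lambda\psi_T$ decays rapidly at the same scale away from $\xi_T$. Since $f_i$ or $\mathcal F_\lambda f_i$ is bounded by $1$, Bessel's inequality gives $\sum|c_T|^2\lessapprox N^{-u}$ over that square. Therefore
\[
\Ent(T_K)\le h(u,0)+m_K-u+o(1),
\]
which is (P3). Summing over all packets of bounded slope instead gives $\Ent(T_K)\le m_K-d_i+o(1)$, so
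\begin{equation}\label{d}
D(0)\ge d_i\ge0.
\end{equation}

\emph{Condition (P2).} Let $(u,v_k,w)\in\cD$ with $w\le w_k=(3+v_k)/2$. By \eqref{equiv}, $T_k$ and $T_K$ determine the cell of type $(u,v_k,w)$. The cell of type $(u,v_{k-1},w)$ and $T_k$ together determine $s_{T_{k-1}}$, because $T_k$ fixes $x$ and $z$ up to an error $\lessapprox N^{-1}$. So the entropy increment between these two types is at least
\[
\Ent(s_{T_{k-1}}\mid T_k,\dots,T_K)-O(\alpha).
\]
By \eqref{fresh} and the chain rule, the normalized mutual information of $T_{k-1}$ and $(T_{k+1},\dots,T_K)$ given $T_k$ is $O(K\alpha)$. The increment is thus at least $b_k-O(K\alpha)$. Summing in $k$ proves (P2) for $v\le v'\le1$, since $K^2\alpha\to0$.

For parameters above $1$ we verify the mirror statement. The variables $q$, $T_{k-1}$ and the $j$th chain determine every cell of type $(u_{k-1},v,w)$. The cell of type $(u_k,v,w)$ and $q$ together determine $T_k$. By \eqref{fresh}, the entropy increment between these types is at least $\nu_k-O(\alpha)$. Summing in $k$, and adding the two ranges when $v<1<v'$, completes the proof of (P2).

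\emph{Condition (P5).} Take a triangle satisfying its hypotheses, and put $w=u+v+\tau$. Inside a cell $Q$ of type $(u,v,u+v)$, call the cells of types
\[
(u,v+\tau,w),\qquad(u+\tau,v,w),\qquad(u+\tau,v+\tau,w)
\]
\emph{curves}, \emph{points} and \emph{flags}, respectively. We intersect each with the coarser cells, which affects only constants. Call a cell of type $\ba$ \emph{heavy} if its probability is at least $N^{-H(\ba)-o(1)}$, with an $o(1)$ that tends to zero sufficiently slowly. By \eqref{uniform}, the cells of $\hat q$ of these four types are all heavy with probability $1-o(1)$.

By Markov's inequality we can choose a heavy $Q$ with two properties. First, it contains at most
\begin{equation}\label{points}
N^{h(u+\tau,v)-h(u,v)+o(1)}
\end{equation}
points of positive probability. Second, at least half of its probability lies in heavy curves that have at least half of their probability in heavy flags. We keep only these curves and their heavy flags.

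Fix $q^0\in Q$, with first coordinate $x^0$, and rescale by
\[
(x,z)\mapsto\big(N^u(x-x^0),\ N^{u+v}(z-\zeta_{q^0}(x))\big),
\]
followed by constant dilations to meet the normalizations of Theorem B. Represent each curve by the rescaled graph of $\zeta_{\bar q}$ for one of its elements $\bar q$. By \eqref{ode} and Gronwall's inequality, these graphs form a transversal family with a uniform constant. For the same reason, the $C^2$ distance between two of them is comparable to the difference of their values $N^{u+v}\zeta_{\bar q}(x^0)$ plus the difference of their values $N^v\bar y$. So a $C^2$ ball of radius $N^{-t}$ corresponds to $O(1)$ cells of type $(u,v+t,u+v+t)$, and conversely.

Let $r\sim N^{-\tau}$ be dyadic. Heavy cells of a given type have equal probabilities up to $N^{o(1)}$. Hence \eqref{uniform} and the hypotheses of (P5) show that the graphs form an $(r,b,N^{o(1)})$-set. They also show that the flags in each curve give an $(r,a,N^{o(1)})$-set of $N^{X(\tau)+o(1)}$ squares on its graph. Each such square is within $O(r)$ of the image of a point of positive probability, and that image has diameter $O(r)$. Comparing Theorem B with \eqref{points} gives (P5).

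\subsection{Proof of \eqref{goal}}
We have obtained a profile for each pair $(i,j)$, always with $h(1,1)=h_0$. Its parameters $\delta,\sigma,\rho$ depend only on the $i$th chain, so we write them as $\delta_i,\sigma_i,\rho_i$. By \eqref{S} and \eqref{d},
\[
S_i+\tfrac23d_i\le\rho_i,\qquad S_i+d_i\le\sigma_i,\qquad S_i+\tfrac12d_i\le\sigma_i-\tfrac12\delta_i.
\]

The first inequality in \eqref{goal} follows from Lemma \ref{key}(a), applied to the two indices with the largest $\rho_i$. The second follows from (b), applied to the two largest $\sigma_i$, if at least two $\sigma_i$ are positive. Otherwise it follows from (d).

For the third it suffices to show $h_0\ge\frac12+\sum_i(\sigma_i)_+-\frac12\delta_3$. If $\sigma_1,\sigma_2>0$, average (b) for $(1,2)$ with (c) for the index $3$. Otherwise we may assume $\sigma_2\le0$, and three cases remain.
\begin{itemize}
\item If $\sigma_1,\sigma_3>0$, average (b) for $(1,3)$ with $h_0\ge1-\delta_3$.
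\item If $\sigma_3\le0$, use (d) for $(1,3)$.
\item If $\sigma_1\le0$, average (c) for the index $3$ with $h_0\ge0$.
\end{itemize}
This proves Lemma \ref{summation}.

\section{Proof of the main theorem}\label{final}

\subsection{The upper bound}
Lemmas \ref{reduce} and \ref{summation} show that, for $f_j\in\cG(d_j)$ with bounded $d_j$,
\begin{equation}\label{restricted}
|\Lambda(\bff)|\lesssim\lambda^{-\gamma+\varepsilon}N^{-\sum_jt_jd_j}
\end{equation}
at the points \eqref{vertices} and their permutations. The set of $(\boldsymbol t;\gamma)$ for which this holds is convex, and it is closed under decreasing the $t_j$.

Let $t_j=1/p_j$, $\gamma=\gamma(\bp)\in[\frac23,\frac56]$ and $m=\min(\frac12,2-2\gamma)$. Then $t_j\le m$ and $\sum_jt_j\le\frac72-3\gamma\le3m$. So $\boldsymbol t$ is dominated by a convex combination of the permutations of $(m,m,\frac72-3\gamma-2m)$. With the exponent $\gamma$ attached, this point lies on the segment joining the third point of \eqref{vertices} to the first or to the second. Thus \eqref{restricted} holds for $(\boldsymbol t;\gamma)$.

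We may assume that $f_j$ is supported in a unit interval and that $\|f_j\|_{p_j}=1$. The part of $f_j$ where $|f_j|>\lambda$ has $L^1$ norm at most $\lambda^{-1}$, and is handled by the trivial estimate. The part where $|f_j|\le1$ lies in $\cG(0)$. The rest splits into $O(\log\lambda)$ pieces on which $2^{k-1}<|f_j|\le2^k$. Such a piece lies in $2^k\cG(d)$ with $N^{-d/p_j}=2^{1-k}$, and here $d\le3p_j$. Summing \eqref{restricted} over the pieces proves \eqref{maineq}.

\subsection{The lower bound}
We work near a point where $\chi\ne0$. The computation used for \eqref{amp} gives, uniformly in $q$,
\[
|\Lambda(\Psi_{1,q},\Psi_{2,q},\Psi_{3,q})|\sim N^{-7/2}=\lambda^{-7/6}.
\]
Since $\|\Psi_{j,q}\|_{p_j}\sim\lambda^{-1/(3p_j)}$, this accounts for the second term in $\gamma(\bp)$.

Next take about $N$ points $q^n$, spaced by $N^{-1}(1,1,1)$, and put $f_j=\sum_n\epsilon_{j,n}\Psi_{j,q^n}$. Let the $\epsilon_{1,n}$ and $\epsilon_{2,n}$ be independent and uniform on the unit circle. Choose $\epsilon_{3,n}$ of modulus one so that the $n$th diagonal term of $\Lambda(\bff)$ is positive. Every other term has mean zero. Hence some choice gives $|\Lambda(\bff)|\gtrsim N\lambda^{-7/6}=\lambda^{-5/6}$, with $\|f_j\|_\infty\lesssim1$.

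Finally, a curve $\Gamma_1$ on which $x_1$ and $\phi_1$ are constant has tangent $(0,\phi_{13},-\phi_{12})$. Choose about $\lambda^{1/2}$ points $q^n$ on it whose second coordinates, and likewise third coordinates, are $\lambda^{-1/2}$-separated. Let $g_{j,n}$ be $e^{-i\lambda\phi_j(q^n)x}$ restricted to $|x-q^n_j|\le c\lambda^{-1/2}$, with $c$ small. Then $|\Lambda(g_{1,n},g_{2,n},g_{3,n})|\sim\lambda^{-3/2}$, and $f_1=g_{1,n}$ does not depend on $n$. Sum the $g_{2,n}$ with independent random phases, and the $g_{3,n}$ with the phases that make the diagonal terms positive. This gives bounded $f_2,f_3$ with $|\Lambda(\bff)|\gtrsim\lambda^{-1}$, while $\|f_1\|_{p_1}\sim\lambda^{-1/(2p_1)}$. Permuting the indices completes the proof of Theorem \ref{main}.

\subsection{Proof of Corollary \ref{class}}
We remove the zero sets of those mixed derivatives that do not vanish identically. If none vanishes identically and $\omega\wedge d\omega\not\equiv0$, we also remove the zero set of $\kappa^2\omega\wedge d\omega$, and Theorem \ref{main} applies. If all three vanish identically, the phase can be absorbed into the $f_j$.

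If only $\phi_{12}$ is nonzero, the form is bilinear in nature and H\"ormander's exponent $1/2$ is valid. It is attained by summing, as above, over about $\lambda^{1/2}$ squares of side $c\lambda^{-1/2}$ along a diagonal.

If only $\phi_{23}$ vanishes identically, then locally $\phi=a(x_1,x_2)+b(x_1,x_3)$. Expand $\chi$ into products, apply H\"ormander's theorem twice, and use Cauchy--Schwarz in $x_1$. This gives the exponent $1$. The last example above uses only $\phi_{12}\phi_{13}\ne0$, so it shows that this exponent is optimal.

Suppose finally that $\kappa\ne0$ and $\omega\wedge d\omega\equiv0$. Let $\Sigma$ be the leaf of $\ker\omega$ through the given point. On $\Sigma$ we have $dx_j\ne0$ and $d\xi_j=s_j\,dx_j$. Hence $\xi_j=g_j'(x_j)$ and $s_j=g_j''(x_j)$ there, for some smooth $g_j$. By \eqref{ident}, the function $\phi-\sum_jg_j(x_j)$ is critical along $\Sigma$, with Hessian $\kappa\omega^2$. Stationary phase across $\Sigma$ shows that H\"ormander's exponent $1/2$ cannot be improved; compare \cite{Ch}.

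\subsection{Proof of Corollary \ref{web}}
After localizing, take $\varphi^1=x_1$, $\varphi^2=x_2$ and $\varphi^3=\varphi$. Composing $\varphi$ with a diffeomorphism of $\R$, which preserves local Sobolev spaces, we may assume $\varphi_{12}\ne0$. Let $\phi=x_3\varphi(x_1,x_2)$ for $|x_3|\sim1$, and put $G=\varphi_{12}/(\varphi_1\varphi_2)$. Then
\[
\varphi_1\varphi_2\,\omega=d\varphi+\frac{dx_3}{x_3G},\qquad\varphi_2G_1-\varphi_1G_2=\partial_1\partial_2\log|\varphi_1/\varphi_2|.
\]
By the first identity, \eqref{nondeg} is equivalent to $d\varphi\wedge dG\ne0$. By the second, this is the curvature hypothesis.

Let $P_\lambda$ be a Littlewood--Paley projection to frequencies of size $\lambda$. The integral in the corollary, with $f_3=P_\lambda f$, is a constant multiple of $\lambda^{1/2}\Lambda(f_1,f_2,\mathcal F_\lambda^{-1}f)$, where the symbol of $P_\lambda$ is absorbed into the cutoff. The part of $f$ away from $\varphi(\operatorname{supp}\chi)$ is negligible. So are the parts of $f_1,f_2,f$ that exceed $\lambda^{10}$ times their $L^3$ norms.

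Decompose the remainder into level sets as before, and use \eqref{restricted} with the second alternative in the definition of $\cG(d_3)$. This bounds the integral by $C\lambda^{-1/3+\varepsilon}\|f_1\|_3\|f_2\|_3\|f\|_3$. Summing over dyadic $\lambda$ proves the inequality.

For sharpness, fix $q$ near a point where $\chi\neq0$. The three differentials $d\varphi^j(q)$ satisfy a linear relation with nonzero coefficients, and their squares span the quadratic forms. So there are quadratic polynomials $P_{j,q}$ with
\[
|P_{j,q}'(\varphi^j(q))|\sim1,\qquad\sum_jP_{j,q}(\varphi^j(x))=O(|x-q|^3).
\]
The functions $e^{i\lambda P_{j,q}(t)}\eta(N(t-\varphi^j(q)))$ give an integral of size $N^{-2}$. Sum them with random phases over about $N$ points of a segment transverse to the three foliations. The resulting $f_j$ are bounded and give an integral $\gtrsim N^{-1}=\lambda^{-1/3}$. Since $\widehat{f_3}$ decays rapidly away from frequencies of size $\lambda$, we have $\|f_3\|_{W^{-s,p}}\lesssim\lambda^{-s}$. Hence $s\le1/3$ is necessary.

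\end{document}
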